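\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{them}{Theorem}
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\M}{\mathbb{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

\title[Volume-preserving flow in the sphere]{Evolution of Convex Hypersurfaces of the Sphere in the Volume-Preserving Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the volume-preserving mean curvature flow in a round sphere of any dimension deforms every smooth convex hypersurface into a geodesic sphere without singularities. Huisken observed in 1987 that this flow does not preserve convexity. We show that it preserves the convexity of an orthogonal projection instead. The argument works in all space forms and gives a single convergence theorem, which contains those of Gage, Huisken and Cabezas-Rivas--Miquel. We also show that highly symmetric locally convex curves on the two-sphere converge to $m$-fold circles.
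\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Nonlocal curvature flows describe interfaces that move by curvature under a global constraint. Let $\M$ be the simply connected space form of dimension $n+1\ge2$ and curvature $K\in\{1,0,-1\}$, and let $M$ be a closed connected $n$-manifold. We consider smooth immersions $X:M\times[0,T)\to\M$ satisfying
\begin{equation}\label{flow}
\left\{\begin{array}{l}
\partial_tX=(\lambda(t)-H)\nu,\\
X(\cdot,0)=X_0.
\end{array}\right.
\end{equation}
Here $\nu$ is a unit normal and $H=\kappa_1+\dots+\kappa_n$ is the mean curvature, which is positive on small spheres with the outward normal. The choice
\begin{equation}\tag{VP}
\lambda(t)=\frac{\int_MH\,d\mu}{\int_Md\mu}
\end{equation}
keeps the enclosed volume fixed and decreases the area. We call it the VP flow. For $n=1$ it is the area-preserving curve shortening flow.

In Euclidean space, Gage \cite{Ga} for $n=1$ and Huisken \cite{Hui} for $n\ge2$ proved that the VP flow takes strictly convex hypersurfaces to round spheres. Other constraints and speeds are treated, for instance, in \cite{Mc,TW}. For immersed locally convex plane curves, Sesum--Tsai--Wang \cite{STW} gave conditions for blow-up and for convergence to an $m$-fold circle, for all positive powers of the curvature. Miura \cite{Mi} showed that every global solution of the planar VP flow converges to a possibly multiply covered circle. In hyperbolic space, convergence was proved by Cabezas-Rivas--Miquel \cite{CM} when $\kappa_i\ge1$, and by Andrews--Chen--Wei \cite{ACW} for hypersurfaces of positive sectional curvature. The global existence results just listed all rest on a form of convexity that the flow preserves.

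In the sphere, convexity is not preserved. If a convex hypersurface other than an equator contains an open piece of an equator, then the nonlocal term pushes this piece across the equator and makes it concave. Huisken pointed out this obstruction in \cite{Hui}. To our knowledge it has remained open whether his theorem holds in the sphere. Convergence is known for nearly round initial data \cite{AF,XLZ}. It is also known for different equations, which involve the distance to a chosen origin: the locally constrained flow of Guan--Li \cite{GL}, and the flow that Cabezas-Rivas--Scheuer \cite{CS} designed to avoid Huisken's obstruction.

\vskip 6pt

The purpose of this paper is to prove the theorem in the sphere for the original flow. We start from a step in \cite[Section 4.3]{STW}, where the derivative of the support function is shown to solve a linear equation with no nonlocal term. That derivative is the normal component of a rotation, and the normal component of any Killing field solves such an equation. In Euclidean space, strict convexity means that the normal components of translations vanish only transversally. In the sphere we replace the translations by the rotations in the planes containing a fixed axis. The corresponding property is the convexity of the orthogonal projection along that axis, and it is preserved for every $\lambda(t)$.

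\subsection{Main Theorems}

A convex body in $\Sp^{n+1}$ is the intersection of the sphere with a closed convex cone, different from $\R^{n+2}$, that has interior points.

\begin{them}\label{them1}
Let $n\ge1$ and let $X_0$ be a smooth embedding onto the boundary of a convex body in $\Sp^{n+1}$. Then the VP flow starting at $X_0$ exists for all time, stays embedded, and converges exponentially in $C^\infty$ to a geodesic sphere enclosing the same volume.
\end{them}

We now introduce the class of hypersurfaces in which the flow stays. Realize $\M$ in $\R^{n+2}$ as the unit sphere, the hyperplane $\{z_0=1\}$ or the upper sheet of the hyperboloid. Let $\cL$ be the space of linear functions on $\R^{n+2}$, also regarded as functions on $\M$. For $y\in\M$ and $d=d(y,\cdot)$, put
\[
\rho_y=1-\cos d,\qquad \rho_y=d^2/2,\qquad \rho_y=\cosh d-1
\]
in the cases $K=1,0,-1$ respectively. Any two of the functions $\rho_y$ differ by an element of $\cL$, so they all lie in one affine space $\cP=\rho_y+\cL$ of dimension $n+2$. Given $\ell\in\cL\setminus\{0\}$, the \emph{shadow} of $X$ is the map
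\[
F:M\to\cP/\R\ell\cong\R^{n+1},\qquad F(x)=\rho_{X(x)}\ \mathrm{mod}\ \ell .
\]
Up to an affine map, the shadow in the sphere is the orthogonal projection of $X$ to $\ker\ell$. In Euclidean space with $\ell\equiv1$, it is $X$ itself.

We say that $X$ is \emph{$\ell$-convex} if
\begin{equation}\label{lconvex}
\ell(\kappa_iX-\nu)>0\quad\text{on }M,\qquad i=1,\dots,n,
\end{equation}
and if, in the case $n=1$, its shadow is a simple curve. The points $[\kappa_iX-\nu]\in\R\mathbb{P}^{n+1}$ are the focal points of $X$. For $n\ge2$, Lemma \ref{shadow} shows that $X$ is $\ell$-convex for some $\ell$ exactly when its focal set misses a projective hyperplane.

\begin{them}\label{them2}
Let $K\in\{1,0,-1\}$ and let $X_0$ be $\ell$-convex. Then the following holds.
\begin{enumerate}
\item For any smooth function $\lambda(t)$, the solution of \eqref{flow} is $\ell$-convex and embedded as long as it exists.
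\item The VP flow exists for all time and converges exponentially in $C^\infty$ to a geodesic sphere.
\end{enumerate}
\end{them}

\noindent\textbf{Remark 1.} For $K=0$ and $\ell\equiv1$, Theorem \ref{them2} is the theorem of Gage and Huisken. For $K=-1$ and $\ell=\cosh r$, with $r$ the distance to a point, \eqref{lconvex} reads $\kappa_i>\tanh r\,\langle\partial_r,\nu\rangle$. This is weaker than the assumption $\kappa_i\ge1$ of \cite{CM}. In all three geometries the class contains nonconvex hypersurfaces. Indeed, \eqref{lconvex} does not involve the curvature where $\ell(X)=0$, so a sphere crossing $\{\ell=0\}$ may be given a small dent there.

\vskip 5pt

\noindent\textbf{Remark 2.} Where $\ell>0$, inequality \eqref{lconvex} is the strict form of the static convexity of Brendle--Wang \cite{BW}. Hu--Li \cite{HL} showed that certain locally constrained flows in hyperbolic space preserve static convexity. For Theorem \ref{them1} we need to let $\ell$ change sign on the hypersurface, since the flow may leave a given hemisphere. We also need to vary $\ell$ in an open set, which is the source of our uniform estimates.

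\vskip 5pt

\noindent\textbf{Remark 3.} Theorem \ref{them2} (1) also applies to the flow that preserves length or surface area. We make no claim about the convergence of that flow.

\vskip 6pt

Our last theorem concerns immersed curves. As in \cite{STW}, a closed plane curve is \emph{highly symmetric} if it has positive curvature, total curvature $2m\pi$ and $q$-fold rotational symmetry, where $m$ and $q$ are coprime and $q>2m$. Thus a shift of the parameter by $1/q$ of its period rotates the curve by $2m\pi/q$. The following is the spherical version of \cite[Theorem 1 (3)]{STW} for the speed $\kappa$.

\begin{them}\label{them3}
Let $X_0$ be a closed curve in the open hemisphere of $\Sp^2$ centered at $a$. Suppose that its central projection to the tangent plane at $a$ is highly symmetric about $a$, with total curvature $2m\pi$. Then the VP flow exists for all time and converges exponentially in $C^\infty$ to an $m$-fold circle centered at $a$.
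\end{them}

In Section 2 we study the shadow and derive the evolution equations. Section 3 contains the basic lemmas, including the preservation of $\ell$-convexity. Theorems \ref{them1} and \ref{them2} are proved in Section 4, and Theorem \ref{them3} in Section 5.

\section{Reformulation of the problem}

We use the following notation.

\vskip 5pt
\begin{tabular}{ll}
$\bar g,\ \bar\nabla$ & the metric and the connection of $\M$\\
$M_t$ & the image of $X(\cdot,t)$\\
$A$ & the Weingarten map $e\mapsto\bar\nabla_e\nu$\\
$V$ & the inward speed $H-\lambda$\\
$f,\ \phi$ & the functions $\ell(X)$ and $\ell(\nu)=\partial_\nu\ell$\\
$S=S_\ell$ & the endomorphism $fA-\phi I$\\
$\Box$ & the operator $\partial_t-\Delta$
\end{tabular}
\vskip 5pt

\noindent Thus \eqref{lconvex} says that $S>0$. On $\M$ we have
\[
\bar\nabla^2\ell=-K\ell\,\bar g\quad(\ell\in\cL),\qquad
\bar\nabla^2\psi=(1-K\psi)\,\bar g\quad(\psi\in\cP).
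\]
For each $z\in\M$, the map $\ell\mapsto(\ell(z),\bar\nabla\ell(z))$ is an isomorphism from $\cL$ onto $\R\times T_z\M$. For $\psi\in\cP$ we write $p=\psi(X)$ and $\chi=\partial_\nu\psi$, and we define
\[
u_\psi=f\chi-p\,\phi .
\]
This function will serve as a support function.

\begin{lem}\label{shadow}
\begin{enumerate}
\item[(a)] If $S$ is invertible everywhere, then it is definite, and the shadow is an immersion with definite second fundamental form.
\item[(b)] If $X$ is $\ell$-convex, then $X$ is an embedding and
\begin{equation}\label{twopoint}
u_{\rho_{X(y)}}(x)\ge0\qquad\text{for all }x,y\in M.
\end{equation}
\item[(c)] $\ell$-convexity persists under any smooth deformation of the pair $(X,\ell)$ along which $S>0$. In particular it is an open condition on $\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
For fixed $x$, the affine function $\Theta_x(\psi)=u_\psi(x)$ does not change when a multiple of $\ell$ is added to $\psi$. So it is defined on $\cP/\R\ell$. Let $\Theta_x'$ be its linear part. If $y=\exp_x(se)$ with $|e|=1$, then at the point $X(x)$ we have
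\[
\rho_{X(y)}=\tfrac12s^2+O(s^3),\qquad
\partial_\nu\rho_{X(y)}=\tfrac12\langle Ae,e\rangle s^2+O(s^3).
\]
Hence $\Theta_x(F(y))=\frac12\langle Se,e\rangle s^2+O(s^3)$. This means that, at $x$,
\[
\Theta_x(F)=0,\qquad \Theta_x'(\nabla_jF)=0,\qquad \Theta'_x(\nabla_i\nabla_jF)=S_{ij}.
\]
Differentiating the second identity gives $(\nabla_i\Theta')(\nabla_jF)=-S_{ij}$. So if $S$ is invertible, then $F$ is an immersion with tangent hyperplane $\{\Theta_x=0\}$, and its second fundamental form is a nonzero multiple of $S_{ij}$. The second fundamental form of a closed hypersurface of $\R^{n+1}$ is definite at some point. Since $M$ is connected, (a) follows.

If $X$ is $\ell$-convex, then $F$ embeds $M$ as the boundary of a convex body. This is Hadamard's theorem for $n\ge2$, and for $n=1$ it holds because $F$ is simple. Hence $X$ is injective, and $\Theta_x\circ F$ does not change sign. This proves (b).

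Finally, a locally convex closed plane curve is simple exactly when its rotation index is $\pm1$. The index is constant under regular homotopies, which proves (c).
\end{proof}

Along \eqref{flow} we have the standard formulas $\partial_td\mu=-HV\,d\mu$, $\bar\nabla_t\nu=\nabla H$ and $\partial_tA=\nabla^2H+V(A^2+KI)$. Simons' identity reads
\[
\Delta A=\nabla^2H+HA^2-|A|^2A+nKA-KHI.
\]
It follows that
\begin{align}
\Box A&=(|A|^2-nK)A+K(2H-\lambda)I-\lambda A^2,\label{evA}\\
\Box H&=(|A|^2+nK)V.\label{evH}
\end{align}

\begin{lem}\label{evolution}
For fixed $\ell\in\cL$ and $\psi\in\cP$, the tensor $S$ and the function $u=u_\psi$ satisfy
\begin{align}
\Box S&=|A|^2S-\lambda AS-2\nabla_{\nabla f}A,\label{evS}\\
\Box u&=(|A|^2+nK)u-(2H-\lambda)f+n\phi.\label{evu}
\end{align}
The tangent field $\xi=f\nabla p-p\nabla f$ satisfies
\begin{equation}\label{xi}
\operatorname{sym}\nabla\xi=fI-uA.
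\end{equation}
\end{lem}

\begin{proof}
Put $\beta=1-Kp$. Restricting $\bar\nabla^2\psi=\beta\bar g$ to the hypersurface gives
\begin{equation}\label{restrict}
\nabla^2p=\beta I-\chi A,\qquad \nabla\chi=A\nabla p.
\end{equation}
By the Codazzi equations, $\Delta\chi=\langle\nabla H,\nabla p\rangle+H\beta-|A|^2\chi$. Also $\partial_tp=-V\chi$ and $\partial_t\chi=-V\beta+\langle\nab H,\nabla p\rangle$. Therefore
\[
\Box p=\lambda\chi-n\beta,\qquad \Box\chi=|A|^2\chi-(2H-\lambda)\beta.
\]
The same formulas hold with $(f,\phi,-Kf)$ in place of $(p,\chi,\beta)$:
\[
\Box f=\lambda\phi+nKf,\qquad \Box\phi=|A|^2\phi+K(2H-\lambda)f.
\]
We insert these and \eqref{evA} into
\[
\Box S=(\Box f)A+f\,\Box A-(\Box\phi)I-2\nabla_{\nabla f}A.
\]
All terms containing $K$ cancel, and we obtain \eqref{evS}. In $\Box u$ the gradient terms cancel, because $\langle\nabla f,\nabla\chi\rangle=\langle\nabla p,\nabla\phi\rangle$. The remaining terms give \eqref{evu}. Finally, $\operatorname{sym}\nabla\xi=f\nabla^2p-p\nabla^2f$, so \eqref{xi} follows from \eqref{restrict}.
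\end{proof}

\section{Some basic lemmas}

We first recall the standard existence theory; see \cite{Hui,CM}. It does not use convexity.

\begin{lem}\label{exist}
For any smooth $X_0$, the VP flow has a unique smooth solution on a maximal interval $[0,T_{\max})$. If $|A|$ is bounded on this interval, then $T_{\max}=\infty$ and each $|\nabla^kA|$ is bounded.
\end{lem}

The next lemma is the main step of the paper. The gradient term in \eqref{evS} has the wrong sign at a null vector of $S$. We cancel it exactly with the extra term in Andrews' form of the tensor maximum principle \cite{And2}. The points where $f=\phi=0$ need a separate, global argument.

\begin{lem}\label{preserve}
Let $X$ solve \eqref{flow} with any smooth $\lambda(t)$. If $X_0$ is $\ell$-convex, then so is $X(\cdot,t)$ for all $t\in[0,T)$.
\end{lem}

\begin{proof}
By Lemma \ref{shadow} (c), it suffices to show that $S$ stays positive. Suppose that $t_0$ is the first time at which this fails. Then $S\ge0$ on $M\times[0,t_0]$, and $(f,\phi)\ne(0,0)$ for $t<t_0$.

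\emph{Step 1: $f$ and $\phi$ have a common zero at time $t_0$.} Suppose not, and let $\mu_0>0$ be the minimum of $(f^2+\phi^2)^{1/2}$ on $M\times[0,t_0]$. Where $f=0$ we have $S=|\phi|I\ge\mu_0I$. Choose $C>\sup|\lambda||A|$, the supremum being over $M\times[0,t_0]$. Choose $\eta\in(0,\mu_0)$ with $S>\eta I$ at $t=0$, and put $\mu(t)=\eta e^{-Ct}$.

There is a first time in $(0,t_0)$ at which $\tilde S=S-\mu I$ has a unit null vector $e_1$, at some point $x$. At this point $f\neq0$. So we can complete $e_1$ to an orthonormal basis of principal directions, in which
\[
\tilde S_{kk}=f(\kappa_k-\kappa_1).
\]
Write $f_k=\nabla_kf$. Since $\nabla\phi=A\nabla f$, we have
\[
\nabla_kS_{ij}=f\,\nabla_kA_{ij}+f_k(\kappa_i-\kappa_k)\delta_{ij}.
\]
As $\tilde S\ge0$ and $\tilde S_{11}=0$, we have $\nabla_kS_{11}=0$. With the Codazzi equations this gives
\begin{equation}\label{crit}
f\,\nabla_kA_{11}=(\kappa_k-\kappa_1)f_k,\qquad
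\nabla_1S_{1k}=(\kappa_k-\kappa_1)f_k\qquad(1\le k\le n).
\end{equation}
Extend $e_1$ to a local vector field $e$ such that, at $x$,
\[
\nabla_1e=-\nabla f/f,\qquad \nabla_ke=0\quad(k\ge2).
\]
The function $\langle\tilde Se,e\rangle$ has a minimum at $x$, and $\tilde Se_1=0$. Hence, by \eqref{crit},
\begin{align*}
0\le\Delta\langle\tilde Se,e\rangle
&=(\Delta S)_{11}-4\sum_k\frac{f_k}{f}\nabla_1S_{1k}+2\sum_k\frac{f_k^2}{f^2}\tilde S_{kk}\\
&=(\Delta S)_{11}-2\sum_k\frac{(\kappa_k-\kappa_1)f_k^2}{f}
=(\Delta S)_{11}-2\nabla_{\nabla f}A_{11}.
\end{align*}
Now \eqref{evS} gives $(\partial_tS)_{11}\ge(|A|^2-\lambda\kappa_1)\mu>-C\mu$. But at a first touching time we must have $(\partial_tS)_{11}\le\mu'=-C\mu$. This is a contradiction.

\emph{Step 2: $M_{t_0}$ is a geodesic sphere, and $S\equiv0$ on it.} Let $f=\phi=0$ at $(x_0,t_0)$. Then $\nabla f\neq0$ there, because $\ell\ne0$. Fix $y\in M$ and let $\psi=\rho_{X(y,t_0)}$. Letting $t\uparrow t_0$ in \eqref{twopoint}, we get $u_\psi(\cdot,t_0)\ge0$. Since $u_\psi(x_0,t_0)=0$, at this point
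\[
0=\nabla u_\psi=\chi\nabla f-p\,A\nabla f .
\]
Hence $\chi=\kappa p$, where the number $\kappa=\langle A\nabla f,\nabla f\rangle/|\nabla f|^2$ does not depend on $y$. So, with $z=X(x_0,t_0)$ and $\nu_0=\nu(x_0,t_0)$, the set $M_{t_0}$ is contained in
\[
\{w\in\M:\ \partial_{\nu_0}\rho_w(z)=\kappa\rho_w(z)\}.
\]
This is the complete totally umbilic hypersurface through $z$ with normal $\nu_0$ and principal curvature $\kappa$. Since $M$ is closed, $M_{t_0}$ is all of it, and it is a geodesic sphere. On this sphere $v=\kappa X-\nu$ is a constant nonzero vector, which spans the line through the center, and $S=\ell(v)I$. Evaluating at $x_0$ gives $\ell(v)=0$.

\emph{Step 3: conclusion.} By Lemma \ref{shadow} (c), we can choose $\ell'$ near $\ell$ such that $X_0$ is $\ell'$-convex and $\ell'(v)<0$. Then $S_{\ell'}<0$ at time $t_0$, so $S_{\ell'}$ first fails to be positive at a time $t_1<t_0$. By Steps 1 and 2 applied to $\ell'$, the hypersurface $M_{t_1}$ is a geodesic sphere at whose center $\ell'$ vanishes. For a given function $\lambda(t)$, solutions of \eqref{flow} are unique. So $M_t$ is a sphere with the same center for all $t\ge t_1$. This gives $\ell'(v)=0$, a contradiction.
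\end{proof}

When $\M$ is not compact we need to keep the flow in a bounded region. For this we use Alexandrov reflection, as in Chow--Gulliver \cite{CG} and McCoy \cite{Mc}.

\begin{lem}\label{bounded}
Let $K\le0$. If a solution of the VP flow is embedded for all $t<T_{\max}$, then it stays in a fixed compact set.
\end{lem}

\begin{proof}
Let $\Omega_t$ be the bounded open set with boundary $M_t$, and take $\nu$ outward. Let $U$ be a closed half-space disjoint from $\overline{\Omega_0}$, and let $\sigma$ be the reflection in $\partial U$. We claim that
\begin{equation}\label{reflect}
\sigma(\Omega_t\cap U)\subset\overline{\Omega_t}.
\end{equation}
Work on a compact time interval. Let $D$ be the signed distance to $M_t$, negative in $\Omega_t$. For some $\varepsilon>0$, the function $D$ is smooth on $\{|D|<\varepsilon\}$ and satisfies $|\partial_tD-\bar\Delta D+\lambda|\le C|D|$ there. The same holds for $D'=D\circ\sigma$. Put
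\[
b(t)=\max_U\,\min(-D,D').
\]
Then $b(0)<0$, and \eqref{reflect} follows once we know that $b\le0$.

Suppose that $0<b(t)<\varepsilon$, and let the maximum be attained at $z$. Then $z\notin\partial U$, since $D=D'$ on $\partial U$. Distance functions have unit gradients, so maximality forces $-D=D'=b$ and $\bar\nabla D=\bar\nabla D'$ at $z$. The function $D'-D$ has zero gradient at $z$, and its restriction to the hypersurface $\{D+D'=0\}$ has a local maximum there. The Hessians of $D$ and $D'$ vanish in the normal direction. Hence $\bar\Delta(D'-D)\le0$, and $\partial_t(D'-D)\le2Cb$ at $z$.

For $s$ near $t$, choose a smooth path $z(s)\in\{D+D'=0\}$ with $z(t)=z$. Then $b(s)\ge\frac12(D'-D)(z(s),s)$, with equality at $s=t$. So the upper left derivative of $b$ at $t$ is at most $Cb$. By Gronwall's inequality $b$ cannot become positive, which proves \eqref{reflect}.

Now let $\overline{\Omega_0}\subset B_r(o)$, let $z\in\Omega_t$, and put $R=d(o,z)$. If $d(o,y)<R-2r$, then every point of $B_r(o)$ is strictly closer to $y$ than to $z$. Applying \eqref{reflect} to the bisector of $y$ and $z$ gives $y\in\overline{\Omega_t}$. Thus $B_{R-2r}(o)\subset\overline{\Omega_t}$, and the volume constraint bounds $R$.
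\end{proof}

\section{The evolution of the volume-preserving flow}

In this section $X$ is a maximal solution of the VP flow. We first prove convergence under three a priori conditions, and then verify them for $\ell$-convex initial data. Constants do not depend on time.

\subsection{The convergence of the VP flow}

We say that the solution has property $(\mathcal Q)$ if there are $\ell\in\cL$, a number $c>0$ and a bounded set $\mathcal B\subset\cP$ such that the following holds.
\begin{enumerate}
\item[(Q1)] All $M_t$ lie in one compact set.
\item[(Q2)] $f\kappa_i-\phi\ge c(1+|\kappa_i|)$ on $M\times[0,T_{\max})$, for all $i$.
\item[(Q3)] For every $t_0$ there is $\psi\in\mathcal B$ such that $u_\psi(\cdot,t)\ge2c$ at all times $t\le t_0$ with $\max_xd(X(x,t),X(x,t_0))\le c$.
\end{enumerate}
By (Q1), the quantities $f,\phi,\nabla f,u_\psi$ and $\xi$ are then uniformly bounded for $\psi\in\mathcal B$.

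\begin{lem}\label{lambda}
Under property $(\mathcal Q)$, we have $|\lambda|\le C$.
\end{lem}

\begin{proof}
Fix a time and take $u=u_\psi$ from (Q3). Summing (Q2) over $i$ gives $c|H|\le fH-n\phi$. By \eqref{xi}, $Hu=nf-\operatorname{div}\xi$. Hence
\begin{align*}
2c^2\int_M|H|\,d\mu&\le\int_Mu(fH-n\phi)\,d\mu\\
&=\int_M\big(nf^2+\langle\nabla f,\xi\rangle-n\phi u\big)d\mu\le C\int_Md\mu.\qedhere
\end{align*}
\end{proof}

The curvature bound follows by the method of Tso \cite{Tso}, with $u_\psi$ in place of the support function.

\begin{lem}\label{curvature}
Under property $(\mathcal Q)$, we have $|A|\le C$.
\end{lem}

\begin{proof}
By (Q2), $c|A|\le fH-n\phi\le C(1+|H|)$, so it suffices to bound $|H|$. If $|H|$ is unbounded, there are times $t_0$, bounded away from $0$, at which
\[
\Lambda=\max_M|H(\cdot,t_0)|=\max_{M\times[0,t_0]}|H|
\]
is arbitrarily large. Put $\tau=c/(2\Lambda)$, so that $\tau<t_0$ for large $\Lambda$. Since $|V|\le2\Lambda$ up to time $t_0$, (Q3) gives a function $u=u_\psi$ with $2c\le u\le C$ on $M\times[t_0-\tau,t_0]$.

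For either sign, let $\Phi=\pm H/(u-c)$. By \eqref{evH} and \eqref{evu},
\[
(u-c)\Box\Phi=2\langle\nabla u,\nabla\Phi\rangle-(|A|^2+nK)(c\Phi\pm\lambda)+\Phi\big((2H-\lambda)f-n\phi\big).
\]
We have $|A|^2\ge c^2\Phi^2/n$ and $|H|\le C|\Phi|$, and $\lambda$ is bounded by Lemma \ref{lambda}. So there are constants $c_1,C_1>0$, independent of $t_0$, such that $\partial_t\Phi\le-c_1\Phi^3$ at every spatial maximum with $\Phi\ge C_1$. It follows that
\[
\Phi(\cdot,t_0)\le\max\{C_1,(2c_1\tau)^{-1/2}\}.
\]
Thus $\Lambda\le C(1+\Lambda^{1/2})$, which is impossible for large $\Lambda$.
\end{proof}

\begin{lem}\label{convergence}
Under property $(\mathcal Q)$, we have $T_{\max}=\infty$, and the following holds.
\begin{enumerate}
\item[(a)] Every sequence of times tending to infinity has a subsequence along which $X$ converges smoothly, after reparametrization, to a covering of a geodesic sphere.
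\item[(b)] Suppose that for some $\gamma>0$ and all large $t$,
\begin{equation}\label{gap}
\int_M|\nabla V|^2d\mu\ge\int_M(|A|^2+nK+\gamma)V^2d\mu .
\end{equation}
Then $X(\cdot,t)$ converges exponentially in $C^\infty$ as $t\to\infty$.
\item[(c)] If $X(\cdot,t)$ is an embedding for all $t$, then the coverings in {\rm(a)} have one sheet, and \eqref{gap} holds.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemmas \ref{exist} and \ref{curvature}, the flow is global and all derivatives of $A$ are bounded. Let $E(t)=\int_MV^2d\mu$. The area has derivative $-E$, so $E$ is integrable. By \eqref{evH} and $\int_MV\,d\mu=0$,
\begin{equation}\label{evE}
E'=-2\int_M|\nabla V|^2d\mu+\int_M\big(2|A|^2+2nK-HV\big)V^2d\mu .
\end{equation}
Hence $E'$ is bounded and $E\to0$.

(a) The hypersurfaces lie in a compact set, and their areas and all $|\nabla^kA|$ are bounded. By the compactness theorem for immersions (see \cite{Br}), a subsequence converges smoothly after reparametrization. The limit has constant mean curvature, since $E\to0$. By (Q3) and the boundedness of $\mathcal B$, it carries a positive function $u=u_\psi$. Let $A^\circ$ be the trace-free part of $A$. On the limit, $\operatorname{div}A^\circ=\frac{n-1}n\nabla H=0$ by the Codazzi equations. So \eqref{xi} gives
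\[
0=\int_M\langle A^\circ,\nabla\xi\rangle\,d\mu=-\int_Mu\,|A^\circ|^2d\mu .
\]
The limit is therefore closed and totally umbilic with constant curvature. Hence it covers a geodesic sphere.

(b) By (a), $\max|V|\to0$. So \eqref{evE} and \eqref{gap} give $E'\le-\gamma E$ for large $t$. By interpolation, $V$ and all its derivatives decay exponentially. Integrating \eqref{flow} in time gives the assertion.

(c) For $n\ge2$ the limit sphere is simply connected. For $n=1$, a curve that is $C^1$-close to a multiply covered circle intersects itself. So the limits have one sheet.

For every Killing field $Y$ of $\M$, the invariance of area and volume gives $\int_MV\langle Y,\nu\rangle\,d\mu=0$. Suppose that \eqref{gap} fails for a sequence $t_j\to\infty$ with $\gamma=1/j$. A subsequence of $V/\|V\|_{L^2}$ then converges, weakly in $H^1$ and strongly in $L^2$, to a function $v$ on a limit sphere. It satisfies $\int v^2=1$ and $\int|\nabla v|^2\le|A|^2+nK$, and it is orthogonal to the constants and to all $\langle Y,\nu\rangle$. On a geodesic sphere, $|A|^2+nK$ is the first positive eigenvalue of $-\Delta$, and the functions $\langle Y,\nu\rangle$ span its eigenspace. This is a contradiction.
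\end{proof}

\subsection{The VP flow for $\ell$-convex hypersurfaces}

\begin{lem}\label{propertyQ}
If $X_0$ is $\ell$-convex, then the VP flow has property $(\mathcal Q)$.
\end{lem}

\begin{proof}
By Lemmas \ref{shadow} and \ref{preserve}, there is a neighborhood $\mathcal U$ of $\ell$ such that $X(\cdot,t)$ is $\ell'$-convex for all $\ell'\in\mathcal U$ and all $t$. In particular the flow is embedded. So (Q1) follows from Lemma \ref{bounded} if $K\le0$, and it is trivial if $K=1$.

By (Q1) there is $\delta>0$ with the following property. At any given $(x,t)$, every pair in $[f-\delta,f+\delta]\times[\phi-\delta,\phi+\delta]$ equals $(\ell'(X),\ell'(\nu))$ for some $\ell'\in\mathcal U$. Applying \eqref{lconvex} and \eqref{twopoint} to these $\ell'$, we obtain
\begin{equation}\label{uniform}
f\kappa_i-\phi\ge\delta(1+|\kappa_i|),\qquad
u_{\rho_w}\ge\delta\,\rho_w(X)\quad\text{for all }w\in M_t.
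\end{equation}
The first inequality is (Q2).

The volumes of the two regions bounded by $M_t$ do not change, so the diameter of $M_t$ is at least some $d_0>0$. Given $t_0$, choose $x_1,x_2\in M$ whose images at time $t_0$ are at distance at least $d_0$, and put
\[
\psi_t=\tfrac12\big(\rho_{X(x_1,t)}+\rho_{X(x_2,t)}\big).
\]
These functions lie in a fixed bounded subset of $\cP$. Let $c\le d_0/4$, and let $t$ be a time as in (Q3). Every point of $\M$ is at distance at least $d_0/4$ from $X(x_1,t)$ or from $X(x_2,t)$. So \eqref{uniform} gives $u_{\psi_t}(\cdot,t)\ge c_0$, with $c_0>0$ depending only on $\delta$ and $d_0$. Moreover $|u_{\psi_t}-u_{\psi_{t_0}}|\le Cc$ at time $t$. Hence (Q3) holds with $\psi=\psi_{t_0}$ if $c$ is small enough.
\end{proof}

\subsection{Proofs of Theorems \ref{them1} and \ref{them2}}

Part (1) of Theorem \ref{them2} follows from Lemmas \ref{preserve} and \ref{shadow}. Part (2) follows from Lemmas \ref{propertyQ} and \ref{convergence}.

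For Theorem \ref{them1}, it remains to show that the boundary of a smooth convex body $\Omega\subset\Sp^{n+1}$ is $\ell$-convex for some $\ell$. Let $\Gamma$ be the cone over $\Omega$. If $\Gamma$ contains a line, then either $\Gamma$ is a half-space or $\partial\Omega$ is singular where it meets that line. In the first case $X_0$ is an equator, which is stationary, and the second case is excluded.

So we may assume that $\Gamma$ contains no line. Then the dual cone
\[
\Gamma^*=\{v:\ \langle v,z\rangle\ge0\text{ for all }z\in\Gamma\}
\]
has interior points. The interiors of $\Gamma$ and $\Gamma^*$ intersect. Otherwise some $v\neq0$ would satisfy $\langle v,\cdot\rangle\ge0$ on $\Gamma$ and $\langle v,\cdot\rangle\le0$ on $\Gamma^*$. The first inequality says that $v\in\Gamma^*$, and the second then gives $|v|^2\le0$.

Take a unit vector $a$ in both interiors, let $\ell=\langle a,\cdot\rangle$, and let $\nu$ be the outward normal. Then $f>0$, because $a$ is interior to $\Gamma^*$. Also $\phi<0$, because $a$ is interior to $\Gamma$. Since $A\ge0$, we get $S=fA-\phi I>0$. The shadow is injective, because the orthogonal projection is injective on the hemisphere $\{\ell>0\}$. Thus $X_0$ is $\ell$-convex, and Theorem \ref{them2} applies. \hfill$\Box$

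\section{The evolution of highly symmetric curves}

In this section $n=K=1$, the curve $X_0$ is as in Theorem \ref{them3}, and $\ell=\langle a,\cdot\rangle$. We write $s$ for arc length, $L$ for length and $\mathbf t=X_s$. We identify the shadow $F$ with the orthogonal projection to $a^\perp$. By uniqueness, the flow keeps the symmetry of $X_0$ under the rotation $\mathcal R$ by $2m\pi/q$ about $a$.

\subsection{The estimates for highly symmetric curves}

We recall an estimate for plane curves; compare \cite{EG} and \cite[Lemma 7.2]{And1}. Let $h(\theta)$ be the support function of a highly symmetric curve about its center, and let $L_*=\int_0^{2m\pi}h\,d\theta$ be its length. Since $h''+h>0$, we have $h(\theta)\ge h(\theta_0)\cos(\theta-\theta_0)$ for $|\theta-\theta_0|\le\pi$, where $\theta_0$ is a maximum point. As $h$ has period $2m\pi/q<\pi$, it follows that
\begin{equation}\label{harnack}
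h\ge\frac{\cos(m\pi/q)}{2m\pi}\,L_*>0.
\end{equation}

Central projection preserves local convexity, so we may choose $\nu$ with $\kappa>0$ on $X_0$. By \eqref{harnack}, the point $a$ lies strictly on the inner side of every tangent great circle of $X_0$, that is, $\phi<0$. Hence $S>0$ on $X_0$, and its shadow is locally convex by Lemma \ref{shadow}. The shadow and the central projection have the same strictly monotone polar angle. So the shadow also has rotation index $m$.

Inequality \eqref{twopoint} fails for $m\ge2$. We replace Lemma \ref{preserve} by a count of zeros.

\begin{lem}\label{sturm}
There is $\delta>0$ such that $S\ge\delta\sqrt{1+\kappa^2}$ for all $t\in[0,T_{\max})$.
\end{lem}

\begin{proof}
We have $\mathbf t_s=-\kappa\nu-X$ and $\partial_t\mathbf t=-\kappa_s\nu$. So for a unit vector $b$, the function $w_b=\langle b,\mathbf t\rangle$ satisfies
\[
\partial_tw_b=(w_b)_{ss}+(1+\kappa^2)w_b .
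\]
It has a multiple zero at a point exactly when $b=\pm(\kappa X-\nu)/\sqrt{1+\kappa^2}$ there.

If $b\perp a$, then $w_b=\langle b,F_s\rangle$ has exactly $2m$ zeros at $t=0$, all simple. By compactness there is $\delta\in(0,1)$ such that the same holds whenever $|\langle a,b\rangle|\le\delta$. Fix such a vector $b$.

At any time, choose a critical point of $f$, and let $\mathbf t_0\perp a$ be the unit tangent there. By symmetry, $w_b$ takes the values $\langle b,\mathcal R^j\mathbf t_0\rangle$, $j=0,\dots,q-1$, in cyclic order. The vectors $\mathcal R^j\mathbf t_0$ make $m$ full turns in steps smaller than $\pi$. So $w_b$ has at least $2m$ zeros at every time.

By Angenent's theorem \cite{Ang}, the number of zeros of $w_b$ is nonincreasing, and it drops strictly at each time when there is a multiple zero. Hence no multiple zero ever occurs. Therefore $S/\sqrt{1+\kappa^2}$ never takes a value in $[-\delta,\delta]$. It is positive at $t=0$, and the lemma follows.
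\end{proof}

\begin{lem}\label{support}
There is $c>0$ such that $-\phi\ge c$ for all $t\in[0,T_{\max})$.
\end{lem}

\begin{proof}
By Lemmas \ref{sturm} and \ref{shadow}, the shadow remains a highly symmetric curve of rotation index $m$. Put $R=(f^2+\phi^2)^{1/2}$. Then $|F_s|=R$, and $R\ge\delta$ by Lemma \ref{sturm}. The unit vector $N=(f\nu-\phi X)/R$ is orthogonal to $a$ and to $F_s$, and $\langle N,F_{ss}\rangle=-S/R<0$. So $N$ is the outward normal of the shadow, whose support function is $\langle N,X\rangle=-\phi/R$. Now \eqref{harnack} gives
\[
-\phi\ge\frac{\delta^2\cos(m\pi/q)}{2m\pi}\,L.
\]

It remains to bound $L$ from below. Since $\frac d{dt}\int\kappa\,ds=\int V\,ds=0$, the total curvature is constant. By the Gauss--Bonnet formula, at $t=0$ it equals $2m\pi$ minus the algebraic area of $X_0$. This area is positive, because $X_0$ winds monotonically around $a$. Hence $0<\int\kappa\,ds<2m\pi$.

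Suppose that $L\to0$ along a sequence of times. By symmetry, a subsequence of the curves shrinks to $a$ or to $-a$. Near these points the orthogonal projection is a chart, in which the curves have rotation index $m$. Their algebraic areas tend to zero, so the Gauss--Bonnet formula gives $|\int\kappa\,ds|\to2m\pi$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{them3}}

Condition (Q1) is trivial, and (Q2) follows from Lemma \ref{sturm}. For $\psi=\rho_a=1-\ell$ we have $u_\psi=-\phi$, so (Q3) follows from Lemma \ref{support}. By Lemma \ref{convergence}, the flow is global and subconverges to coverings of circles.

Each limit circle is invariant under $\mathcal R$, which has order $q\ge3$. So it is centered at $a$. Its shadow is a regular curve of rotation index $m$, so the circle is covered $m$ times. Consequently $1+\kappa^2-(2m\pi/L)^2\to0$ uniformly as $t\to\infty$.

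The function $V$ has mean zero and period $L/q$. Wirtinger's inequality gives
\[
\int V_s^2\,ds\ge\Big(\frac qm\Big)^2\Big(\frac{2m\pi}L\Big)^2\int V^2ds .
\]
Since $q>m$ and $L$ is nonincreasing, \eqref{gap} holds for large $t$. Lemma \ref{convergence} (b) completes the proof. \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{AF} N. D. Alikakos and A. Freire, The normalized mean curvature flow for a small bubble in a Riemannian manifold, J. Differential Geom. 64 (2003), 247--303.

\bibitem{And1} B. Andrews, Classification of limiting shapes for isotropic curve flows, J. Amer. Math. Soc. 16 (2003), 443--459.

\bibitem{And2} B. Andrews, Pinching estimates and motion of hypersurfaces by curvature functions, J. Reine Angew. Math. 608 (2007), 17--33.

\bibitem{ACW} B. Andrews, X. Chen and Y. Wei, Volume preserving flow and Alexandrov--Fenchel type inequalities in hyperbolic space, J. Eur. Math. Soc. 23 (2021), 2467--2509.

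\bibitem{Ang} S. Angenent, The zero set of a solution of a parabolic equation, J. Reine Angew. Math. 390 (1988), 79--96.

\bibitem{BW} S. Brendle and M.-T. Wang, A Gibbons--Penrose inequality for surfaces in Schwarzschild spacetime, Comm. Math. Phys. 330 (2014), 33--43.

\bibitem{Br} P. Breuning, Immersions with bounded second fundamental form, J. Geom. Anal. 25 (2015), 1344--1386.

\bibitem{CM} E. Cabezas-Rivas and V. Miquel, Volume preserving mean curvature flow in the hyperbolic space, Indiana Univ. Math. J. 56 (2007), 2061--2086.

\bibitem{CS} E. Cabezas-Rivas and J. Scheuer, The quermassintegral-preserving mean curvature flow in the sphere, Anal. PDE 17 (2024).

\bibitem{CG} B. Chow and R. Gulliver, Aleksandrov reflection and geometric evolution of hypersurfaces, Comm. Anal. Geom. 9 (2001), 261--280.

\bibitem{EG} C. L. Epstein and M. Gage, The curve shortening flow, in: Wave Motion: Theory, Modelling, and Computation, Springer, 1987, 15--59.

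\bibitem{Ga} M. Gage, On an area-preserving evolution equation for plane curves, Contemp. Math. 51 (1986), 51--62.

\bibitem{GL} P. Guan and J. Li, A mean curvature type flow in space forms, Int. Math. Res. Not. (2015), 4716--4740.

\bibitem{HL} Y. Hu and H. Li, Geometric inequalities for static convex domains in hyperbolic space, Trans. Amer. Math. Soc. 375 (2022), 5587--5615.

\bibitem{Hui} G. Huisken, The volume preserving mean curvature flow, J. Reine Angew. Math. 382 (1987), 35--48.

\bibitem{Mc} J. A. McCoy, The mixed volume preserving mean curvature flow, Math. Z. 246 (2004), 155--166.

\bibitem{Mi} T. Miura, Asymptotic circularity of immortal area-preserving curvature flows, arXiv:2410.06183.

\bibitem{STW} N. Sesum, D.-H. Tsai and X.-L. Wang, Evolution of locally convex closed curves in the area-preserving and length-preserving curvature flows, arXiv:1708.04827.

\bibitem{TW} D.-H. Tsai and X.-L. Wang, On length-preserving and area-preserving nonlocal flow of convex closed plane curves, Calc. Var. Partial Differential Equations 54 (2015), 3603--3622.

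\bibitem{Tso} K. Tso, Deforming a hypersurface by its Gauss--Kronecker curvature, Comm. Pure Appl. Math. 38 (1985), 867--882.

\bibitem{XLZ} H. Xu, Y. Leng and E. Zhao, Volume-preserving mean curvature flow of hypersurfaces in space forms, Internat. J. Math. 25 (2014).

\end{thebibliography}

\end{document}
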